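\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb,mathtools}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\frenchspacing

\title[Linear actions of amenable groups]{Linear actions of amenable groups: F\o lner subspaces and submodular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero module over the group algebra of an amenable group, over any field, contains almost invariant finite-dimensional subspaces, with isoperimetric bounds at least as good as those of the group. More generally, any F\o lner set can be made almost invariant with respect to a given invariant polymatroid function by deleting a small proportion of its points.

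As applications we characterise amenability by the solvability of underdetermined linear systems in arbitrary modules, and we show that the simple quotients of the group ring of an amenable group are stably finite.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group, $k$ a field, and $k[\Gamma]$ the group algebra. The group $\Gamma$ is \textit{amenable} if, for every finite set $S\subset\Gamma$ containing the identity and every $\varepsilon>0$, one can find a nonempty finite set $E\subset\Gamma$ with $|SE|\le(1+\varepsilon)|E|$. Replacing sets by subspaces and cardinality by dimension leads to the following notion (cf. \cite{Elek}, \cite{B1}, \cite{Gromov}).

\begin{defi}\label{d:amenable}
A left $k[\Gamma]$-module $M$ is \textit{amenable} if, for all $S$ and $\varepsilon$ as above, there is a nonzero finite-dimensional subspace $U\subset M$ such that $SU\coloneqq\sum_{s\in S}sU$ satisfies
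\[
\dim SU\le(1+\varepsilon)\dim U .
\]
\end{defi}

Bartholdi \cite{B1} proved that $\Gamma$ is amenable if and only if the module $k[\Gamma]$ is, and that a permutation module is amenable if and only if the underlying $\Gamma$-set is. Every nonempty $\Gamma$-set of an amenable group is amenable. This paper is concerned with the linear version of that fact: \textit{is every nonzero module of an amenable group amenable?}

If $\Gamma$ has subexponential growth, the spans of suitable balls will do. For general amenable groups, the usual argument for $\Gamma$-sets consists in pushing an invariant mean forward along an orbit map, and this is not available for modules. A cyclic module is a quotient of $k[\Gamma]$, but the image of a F\o lner set may be far from invariant (Example \ref{e:sharp}), and quotients of amenable algebras need not be amenable (Example \ref{e:algebra}). The difficulty is that the span of $Ev$, $v\in M$, can have much smaller dimension than $|E|$, in which case a small boundary may account for most of it. For unitary representations one has Bekka's theorem \cite{Bekka}, but it measures almost invariance by Schatten norms and gives no control of dimensions.

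We answer the question affirmatively, with a bound which depends neither on the field nor on the module.

\begin{theo}\label{t:main}
Let $M$ be a $k[\Gamma]$-module and $V\subset M$ a nonzero finite-dimensional subspace. Let $S,E\subset\Gamma$ be nonempty finite sets with $1\in S$. Then there is a nonempty subset $F\subset E$ such that
\begin{equation}\label{eq:main}
\frac{\dim SFV}{\dim FV}\le\frac{|SE|}{|E|}.
\end{equation}
In particular, if $\Gamma$ is amenable, then so is every nonzero $k[\Gamma]$-module.
\end{theo}

The proof uses only that $F\mapsto\dim FV$ is monotone, submodular and translation invariant. In Section \ref{s:folner} we treat all set functions of this kind, and we show that $F$ can be chosen to fill most of $E$ at a controlled cost. Theorem \ref{t:main} is deduced in Section \ref{s:modules}. Section \ref{s:equations} contains a characterisation of amenability in terms of linear equations and algebraic actions. In Section \ref{s:rings} we extend to all quotients of the group ring several finiteness properties known for the group ring itself.

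The filtration used in Section \ref{s:folner} is the principal partition of combinatorial optimisation (cf. \cite{Fujishige}), and its monotonicity is an instance of a theorem of Topkis \cite{Topkis}. Passing to an extremal subset is also familiar from Petridis' proof of Pl\"unnecke's inequality \cite{Petridis}. Our contribution is to compare the filtrations of $E$ and $SE$ and to integrate over their parameter.

The closest earlier work is that of Bartholdi (\cite{B1}, \cite{B2}), and we claim no credit for formulating the last assertion of Theorem \ref{t:main}. We know of no earlier proof of it. We do recall that Bartholdi uses a related density filtration in recent work on amenability of Lie and Hopf algebras. We have not been able to consult that work and cannot exclude an overlap with the linear case of our results.

\subsection{Notation}
All rings and modules are unital. The letter $S$ always denotes a finite subset of $\Gamma$ which contains the identity $1$. If $\Gamma$ acts on a set $Y$ and $E\subset Y$, we write $SE=\{sy:s\in S,\,y\in E\}$. The collection of finite subsets of $Y$ is denoted by $\mathcal F(Y)$. A sequence $(E_n)$ of nonempty sets in $\mathcal F(Y)$ is a \textit{F\o lner sequence} if $|SE_n|/|E_n|\to1$ for every $S$. The group $\Gamma$ acts on itself by left translation.

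\subsection{Submodular functions}
A map $\rho\colon\mathcal F(Y)\longrightarrow[0,\infty)$ will be called a \textit{polymatroid function} if
\begin{enumerate}
\item $\rho(F)=0$ if and only if $F=\varnothing$;
\item $\rho(F)\le\rho(F')$ whenever $F\subset F'$;
\item $\rho$ is \textit{submodular}, i.e., $\rho(F\cup F')+\rho(F\cap F')\le\rho(F)+\rho(F')$ for all $F,F'$.
\end{enumerate}
It is \textit{invariant} if $\rho(\gamma F)=\rho(F)$ for all $\gamma\in\Gamma$ and $F\in\mathcal F(Y)$.

\section{F\o lner sets for submodular functions}\label{s:folner}

Throughout this section $\Gamma$ acts on a set $Y$, and $\rho$ is an invariant polymatroid function on $\mathcal F(Y)$. No amenability is assumed in the following theorem.

\begin{theo}\label{t:trim}
Let $E\in\mathcal F(Y)$ be nonempty, and put $\delta=|SE\smallsetminus E|/|E|$. For every $\theta\in(0,1]$ there is a subset $F\subset E$ with
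\begin{equation}\label{eq:trim}
|F|>(1-\theta)|E|\qquad\text{and}\qquad\rho(SF)\le\Bigl(1+\frac\delta\theta\Bigr)\rho(F).
\end{equation}
\end{theo}

The proof requires two lemmas. For $t\ge0$ and $E,F\in\mathcal F(Y)$ we set
\[
g_t(F)=|F|-t\rho(F),\qquad\Phi_E(t)=\max_{F\subset E}g_t(F).
\]
Submodularity of $\rho$ gives
\begin{equation}\label{eq:super}
g_t(F\cup F')+g_t(F\cap F')\ge g_t(F)+g_t(F').
\end{equation}
If $F,F'\subset E$ both attain the maximum $\Phi_E(t)$, then \eqref{eq:super} shows that $F\cup F'$ attains it as well. Hence there is a largest subset of $E$ on which the maximum is attained. We denote it by $E_t$.

\begin{lemm}\label{l:monotone}
Let $t\ge0$ and $E,E'\in\mathcal F(Y)$.
\begin{enumerate}
\item If $E\subset E'$, then $E_t\subset E'_t$;
\item $(\gamma E)_t=\gamma E_t$ for every $\gamma\in\Gamma$;
\item $SE_t\subset(SE)_t$.
\end{enumerate}
\end{lemm}

\begin{proof}
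Suppose that $E\subset E'$. As $E_t\cap E'_t$ is a subset of $E$, we have $g_t(E_t\cap E'_t)\le g_t(E_t)$. By \eqref{eq:super},
\[
g_t(E_t\cup E'_t)\ge g_t(E'_t)+g_t(E_t)-g_t(E_t\cap E'_t)\ge\Phi_{E'}(t).
\]
Thus $E_t\cup E'_t$ is a maximiser among the subsets of $E'$, and is therefore contained in $E'_t$. This proves (1). Assertion (2) holds because $g_t$ is invariant. Finally, (1) and (2) yield $sE_t=(sE)_t\subset(SE)_t$ for every $s\in S$, which is (3).
\end{proof}

\begin{lemm}\label{l:integral}
The function $\Phi_E$ is continuous, $\Phi_E(0)=|E|$, and $\Phi_E(t)=0$ for all sufficiently large $t$. For every $T\ge0$,
\begin{equation}\label{eq:integral}
\int_0^T\rho(E_t)\,dt=|E|-\Phi_E(T).
\end{equation}
\end{lemm}

\begin{proof}
Being the maximum of finitely many affine functions, $\Phi_E$ is continuous and piecewise affine, and clearly $\Phi_E(0)=|E|$. If $t$ is large, then $g_t(F)<0=g_t(\varnothing)$ for every nonempty $F\subset E$, so that $\Phi_E(t)=0$.

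The affine function $r\mapsto|E_t|-r\rho(E_t)$ is bounded above by $\Phi_E(r)$, with equality at $r=t$. Hence $\Phi_E'(t)=-\rho(E_t)$ at every $t>0$ where $\Phi_E$ is differentiable. This excludes only finitely many $t$, and \eqref{eq:integral} follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trim}]
By Lemma \ref{l:integral} there is a smallest $T$ with $\Phi_E(T)=(1-\theta)|E|$, and $T>0$. Equation \eqref{eq:integral} gives
\begin{equation}\label{eq:first}
\int_0^T\rho(E_t)\,dt=\theta|E|.
\end{equation}
Since $E\subset SE$ we have $\Phi_{SE}(T)\ge\Phi_E(T)$. Applying \eqref{eq:integral} to $SE$ we obtain
\begin{equation}\label{eq:second}
\int_0^T\rho\bigl((SE)_t\bigr)\,dt\le(1+\delta)|E|-(1-\theta)|E|=(\theta+\delta)|E|.
\end{equation}
Comparison of \eqref{eq:first} and \eqref{eq:second} shows that
\[
\rho\bigl((SE)_t\bigr)\le\Bigl(1+\frac\delta\theta\Bigr)\rho(E_t)
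\]
for some $t\in(0,T)$. Put $F=E_t$. By Lemma \ref{l:monotone} (3) and monotonicity of $\rho$, the left hand side is at least $\rho(SF)$. Moreover, $|F|\ge g_t(F)=\Phi_E(t)>(1-\theta)|E|$ by the minimality of $T$.
\end{proof}

\begin{coro}\label{c:sequence}
For every F\o lner sequence $(E_n)$ in $Y$ there are nonempty subsets $F_n\subset E_n$ such that
\[
\lim_{n\to\infty}\frac{|F_n|}{|E_n|}=1\qquad\text{and}\qquad\lim_{n\to\infty}\frac{\rho(SF_n)}{\rho(F_n)}=1\quad\text{for every }S.
\]
\end{coro}

\begin{proof}
Choose finite sets $1\in S_1\subset S_2\subset\cdots$ which exhaust $\Gamma$ so slowly that $\delta_n=|S_nE_n\smallsetminus E_n|/|E_n|$ tends to $0$. Apply Theorem \ref{t:trim} to $S_n$, $E_n$ and $\theta_n=\min\{1,\sqrt{\delta_n}+1/n\}$. Both $\theta_n$ and $\delta_n/\theta_n$ tend to $0$, and every $S$ is eventually contained in $S_n$.
\end{proof}

Subadditivity gives $\rho(SE_n)-\rho(E_n)=o(|E_n|)$ when $Y=\Gamma$. The content of Corollary \ref{c:sequence} thus lies in the case where $\rho(E_n)=o(|E_n|)$. Here are two nonlinear examples.

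\begin{exam}\label{e:entropy}
Let $\Gamma$ be amenable, and let $(E_n)$ be a F\o lner sequence in $\Gamma$.
\begin{enumerate}
\item Suppose that $\Gamma$ acts by measure preserving transformations on a probability space, and that $\mathcal P$ is a partition with Shannon entropy $0<H(\mathcal P)<\infty$. Put $\mathcal P^F=\bigvee_{\gamma\in F}\gamma\mathcal P$. Then $F\mapsto H(\mathcal P^F)$ is an invariant polymatroid function. Hence there are sets $F_n\subset E_n$ with $|F_n|/|E_n|\to1$ and $H(\mathcal P^{SF_n})/H(\mathcal P^{F_n})\to1$ for every $S$, even if the action has zero entropy.
\item If $\Gamma$ acts by $k$-automorphisms on a field $K\supset k$, and if $a\in K$ is transcendental over $k$, the same conclusion holds for the transcendence degree of $k(\gamma a:\gamma\in F)$ over $k$.
\end{enumerate}
\end{exam}

\section{Amenable modules}\label{s:modules}

\begin{proof}[Proof of Theorem \ref{t:main}]
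For $F\in\mathcal F(\Gamma)$ put $\rho(F)=\dim FV$. This function is monotone and vanishes only at $\varnothing$. It is invariant, since every $\gamma$ acts on $M$ as a linear automorphism. It is submodular, because
\[
(F\cup F')V=FV+F'V\qquad\text{and}\qquad(F\cap F')V\subset FV\cap F'V.
\]
Theorem \ref{t:trim} with $\theta=1$ now gives a nonempty set $F\subset E$ satisfying \eqref{eq:main}. If $\Gamma$ is amenable we choose $E$ with $|SE|\le(1+\varepsilon)|E|$ and set $U=FV$.
\end{proof}

Some authors require the almost invariant subspaces to exhaust the module (cf. \cite{Elek}). This stronger property holds as well.

\begin{coro}\label{c:exhaust}
Let $\Gamma$ be amenable, $M$ a $k[\Gamma]$-module, and $W\subset M$ a finite-dimensional subspace. For every $S$ and $\varepsilon>0$ there is a finite-dimensional subspace $U\supset W$ with $\dim SU\le(1+\varepsilon)\dim U$.
\end{coro}

\begin{proof}
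If $\dim M<\infty$ take $U=M$. Otherwise choose a nonzero finite-dimensional $V\subset M$ with $\dim SW\le\frac\varepsilon2\dim V$. Theorem \ref{t:main} provides a nonempty finite set $F$ with $\dim SFV\le(1+\frac\varepsilon2)\dim FV$. As $\dim V\le\dim FV$, the space $U=FV+W$ satisfies
\[
\dim SU\le\dim SFV+\dim SW\le(1+\varepsilon)\dim FV\le(1+\varepsilon)\dim U.\qedhere
\]
\end{proof}

A sequence $(M_n)$ of finite-dimensional representations of $\Gamma$ with $\dim M_n\to\infty$ is a \textit{dimension expander} with respect to $S$, with constant $c>0$, if $\dim SU\ge(1+c)\dim U$ for all subspaces $U\subset M_n$ with $\dim U\le\frac12\dim M_n$ (cf. \cite{LZ}). Amenable groups do not give rise to expander graphs \cite{LW}. The uniformity in Theorem \ref{t:main} yields the linear analogue in every characteristic.

\begin{coro}\label{c:expander}
If $(M_n)$ is a dimension expander with respect to $S$ with constant $c$, over arbitrary fields $k_n$, then $|SE|\ge(1+c)|E|$ for every $E\in\mathcal F(\Gamma)$. In particular, $\Gamma$ is not amenable.
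\end{coro}

\begin{proof}
Let $E\ne\varnothing$, and choose $n$ with $\dim M_n\ge2|E|$. Apply Theorem \ref{t:main} to a line $V\subset M_n$. Then $0<\dim FV\le|E|\le\frac12\dim M_n$, and \eqref{eq:main} gives $1+c\le|SE|/|E|$.
\end{proof}

The constant in \eqref{eq:main} cannot be lowered: if $\Gamma=\Z$, $M=k[\Z]$, $V=k$, $S=\{0,1\}$, and if $E$ is an interval, then the left hand side is at least $|SE|/|E|$ for every nonempty $F\subset E$. The next example shows that passing to a subset of $E$ is necessary, and that the term $\delta/\theta$ in \eqref{eq:trim} is optimal up to a factor of $2$.

\begin{exam}\label{e:sharp}
Let $(a,b)\in\Gamma=\Z^2$ act on $M=k[u^{\pm1}]$ as multiplication by $u^a$. Put $V=k$ and $S=\{(0,0),(1,0)\}$. Then $\dim FV$ is the cardinality of the projection of $F$ to the first axis.

Fix integers $\ell\ge1$ and $m\ge2$. Let $B_n$ be a box of width $n$ and height $(m-1)\ell n$, and let $T_n$ be a union of $n^2$ horizontal segments with $\ell$ points each. We place the box and the segments so that their projections to the first axis have mutual distances at least $2$. The set $E_n=B_n\cup T_n$ has $m\ell n^2$ points, and
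\[
\delta_n=\frac{|SE_n\smallsetminus E_n|}{|E_n|}=\frac{(m-1)\ell n+n^2}{m\ell n^2}\longrightarrow\frac1{m\ell}.
\]
Put $\theta=1/(2m)$. A subset $F\subset E_n$ with $|F|>(1-\theta)|E_n|$ contains $N>\ell n^2/2$ points of $T_n$, and hence meets at least $N/\ell$ segments. Therefore
\[
\frac{\dim SFV-\dim FV}{\dim FV}\ge\frac{N/\ell}{N+n}=\frac{1-o(1)}\ell=(1-o(1))\frac{\delta_n}{2\theta}.
\]
If we take $\ell=1$ and $m=n$ instead, then $(E_n)$ is a F\o lner sequence in $\Z^2$ for which $\dim SE_nV/\dim E_nV\to2$.
\end{exam}

\begin{exam}\label{e:algebra}
Amenability of a module over an arbitrary $k$-algebra $A$ is defined as in Definition \ref{d:amenable}, with $S$ a finite subset of $A$. The algebra $A=k[u]\times k\langle x,y\rangle$ is amenable as a module over itself, as one sees from the spaces of polynomials of bounded degree in the first factor. Its quotient $k\langle x,y\rangle$ is not, since $\dim(xU+yU)=2\dim U$ for every finite-dimensional subspace $U$ of the free algebra. Theorem \ref{t:main} is thus not a formal consequence of the amenability of the algebra $k[\Gamma]$.
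\end{exam}

\section{Linear equations and algebraic actions}\label{s:equations}

An $m\times n$ matrix $A=(a_{ij})$ over $\Z[\Gamma]$ defines, for every left $\Z[\Gamma]$-module $M$, an additive map
\[
A_M\colon M^n\longrightarrow M^m,\qquad(A_Mx)_i=\sum\nolimits_{j=1}^na_{ij}x_j .
\]
This applies in particular to an \textit{algebraic $\Gamma$-action}, i.e., to a compact metrisable abelian group $X$ on which $\Gamma$ acts by continuous automorphisms.

Put $\T=\R/\Z$. The character group $M^\vee=\Hom(M,\T)$ of the discrete group $M$ is a left $\Z[\Gamma]$-module under $(\gamma\chi)(x)=\chi(\gamma^{-1}x)$, and it is nonzero if $M$ is. The map dual to $A_M$ is $(A^*)_{M^\vee}$, where $A^*$ is obtained by transposing $A$ and inverting all group elements. Hence $A_M$ is surjective if and only if $(A^*)_{M^\vee}$ is injective, and $A_M$ is injective if and only if $(A^*)_{M^\vee}$ is surjective.

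\begin{theo}\label{t:equations}
For a countable group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is amenable;
\item For every field $k$, every nonzero $k[\Gamma]$-module is amenable;
\item If $m<n$, then $A_M$ has nonzero kernel for every $m\times n$ matrix $A$ over $\Z[\Gamma]$ and every nonzero $\Z[\Gamma]$-module $M$;
\item If $m>n$, then $A_M$ is not surjective for any $m\times n$ matrix $A$ over $\Z[\Gamma]$ and any nonzero $\Z[\Gamma]$-module $M$;
\item Assertion \textup{(4)} holds whenever $M=X\ne\{0\}$ is an algebraic $\Gamma$-action.
\end{enumerate}
\end{theo}

\begin{proof}
The implication (1)$\Rightarrow$(2) is Theorem \ref{t:main}.

Assume (2), and let $A$ and $M$ be as in (3). If the additive group of $M$ has torsion, we replace $M$ by its nonzero submodule $\{x:px=0\}$ for a suitable prime $p$. Otherwise we replace $M$ by $\Q\otimes M$; a nonzero solution in this module gives one in $M$ after clearing denominators. We may thus assume that $M$ is a $k[\Gamma]$-module for some field $k$. Let $S$ contain the supports of all entries of $A$, and choose a nonzero finite-dimensional subspace $U\subset M$ with $\dim SU<\frac nm\dim U$. Then $A_M$ maps $U^n$ linearly into the space $(SU)^m$ of smaller dimension. This proves (3).

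The implication (3)$\Rightarrow$(4) follows by applying (3) to $A^*$ and $M^\vee$, and (5) is a special case of (4).

Finally, suppose that $\Gamma$ is not amenable. Bartholdi \cite{B3} proved that there are then a finite field $K$, an integer $r$, and an injective homomorphism of free right $K[\Gamma]$-modules $K[\Gamma]^r\longrightarrow K[\Gamma]^{r-1}$. Choose a basis of $K$ over its prime field $\F_p$, and lift the resulting matrix over $\F_p[\Gamma]$ to $\Z[\Gamma]$. We obtain an $m\times n$ matrix $A$ with $m<n$ for which $A_{\F_p[\Gamma]}$ is injective. For the full shift $X=\F_p[\Gamma]^\vee$ the map $(A^*)_X\colon X^m\longrightarrow X^n$ is surjective, so that (5) fails.
\end{proof}

\begin{rema}\label{r:field}
For $M=k[\Gamma]$, the dimension count in the proof of (2)$\Rightarrow$(3) is Tamari's argument \cite{Tamari}. It applies without change to matrices over $k[\Gamma]$ acting on any amenable $k[\Gamma]$-module.
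\end{rema}

\section{Quotients of group rings}\label{s:rings}

A ring $R$ is \textit{stably finite} if $AB=1$ implies $BA=1$ for square matrices $A,B$ over $R$. Given a sequence $(U_n)$ of nonzero finite-dimensional vector spaces over a field, we put
\begin{equation}\label{eq:product}
\mathcal M=\prod\nolimits_n\End(U_n)\Big/\bigl\{(a_n):\rk a_n/\dim U_n\to0\bigr\}.
\end{equation}
This ring is nonzero. It is stably finite, since $\rk(1-AB)=\rk(1-BA)$ for square matrices $A,B$ over a field.

The passage from almost invariant subspaces to the properties in the next theorem is well known (cf. \cite{Tamari}, \cite{Elek}, \cite{AP}). Theorem \ref{t:main} makes it available for every ring which is spanned by an amenable group of units.

\begin{theo}\label{t:rings}
Let $\Gamma$ be amenable, and let $R$ be a nonzero quotient ring of $\Z[\Gamma]$, or of $k[\Gamma]$ for some field $k$.
\begin{enumerate}
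\item There is a unital homomorphism from $R$ to a ring of the form \eqref{eq:product};
\item If $R$ is simple, then it is stably finite;
\item If $m<n$, then there is neither an injective $R$-linear map $R^n\longrightarrow R^m$ nor a surjective $R$-linear map $R^m\longrightarrow R^n$;
\item If $R$ has no zero-divisors, then it is a left and right Ore domain.
\end{enumerate}
\end{theo}

\begin{proof}
There is a nonzero left $R$-module $M$ which is a vector space over a field, and on which $R$ acts linearly. Indeed, for a quotient of $k[\Gamma]$ we take $M=R$. For a quotient of $\Z[\Gamma]$ we take $\Q\otimes R$ or, if this is zero, the $p$-torsion $\{a\in R:pa=0\}$ for a suitable prime $p$. By Theorem \ref{t:main} there are nonzero finite-dimensional subspaces $U_n\subset M$ with $\dim SU_n/\dim U_n\to1$ for every $S$.

Choose linear projections $P_n\colon M\longrightarrow U_n$, and define $\phi_n(a)\in\End(U_n)$ by $\phi_n(a)x=P_n(ax)$. The maps $\phi_n$ are additive and unital. Let $a,b\in R$, and let $S$ contain the support of a preimage of $b$ in the group ring. The endomorphism $\phi_n(ab)-\phi_n(a)\phi_n(b)$ vanishes on $\{x\in U_n:bx\in U_n\}$, whence
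\[
\rk\bigl(\phi_n(ab)-\phi_n(a)\phi_n(b)\bigr)\le\dim SU_n-\dim U_n=o(\dim U_n).
\]
The sequence $(\phi_n)$ therefore induces a unital homomorphism $R\longrightarrow\mathcal M$, which proves (1). If $R$ is simple this homomorphism is injective, and (2) follows.

The opposite ring of $R$ is again a quotient of the group ring, so it suffices to prove (3) and (4) on one side. A homomorphism of right modules $R^n\longrightarrow R^m$ is left multiplication by a matrix, which we lift to the group ring. If $m<n$, it has nonzero kernel by Theorem \ref{t:equations} or Remark \ref{r:field}, applied to the left module $R$. A surjection $R^m\longrightarrow R^n$ would have an injective section. This proves (3).

If $R$ has no zero-divisors and $a,b\in R$ are nonzero, then (3) gives $(x,y)\ne(0,0)$ with $ax=by$. Both $x$ and $y$ must be nonzero, so that $aR\cap bR\ne\{0\}$. This is the right Ore condition.
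\end{proof}

\begin{exam}\label{e:leavitt}
For $n\ge2$ the Leavitt algebra $L=L_k(1,n)$ is nonzero and satisfies $L\cong L^n$ as a right module. By Theorem \ref{t:rings} (3), no group of units which spans $L$ is amenable.
\end{exam}

\begin{coro}\label{c:division}
The subring generated by an amenable subgroup of the multiplicative group of a division ring is an Ore domain.
\end{coro}

\begin{proof}
Any two elements of this subring lie in the subring generated by a finitely generated subgroup, to which Theorem \ref{t:rings} (4) applies.
\end{proof}

\subsection*{Remark}
We close with a question which our argument does not answer. Theorem \ref{t:main} locates the dimension of the almost invariant subspace only between $\dim V$ and $|E|\dim V$. Let $\Gamma$ be amenable, and fix $S$ and $\varepsilon>0$. Does every representation of sufficiently large finite dimension $d$ contain a subspace $U$ with $d/3\le\dim U\le2d/3$ and $\dim SU\le(1+\varepsilon)\dim U$?

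\end{document}
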